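\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{coroll}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Tg}{\mathcal{T}}
\newcommand{\drift}{\vec{\Delta}}
\newcommand{\vecu}{\vec{u}}
\newcommand{\tl}[1]{\underline{#1}}
\newcommand{\hd}[1]{\overline{#1}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\LARGE\textbf{Condition (T) for all random walks\\[2pt] in Dirichlet environment with non-zero drift}}

\vspace{.6cm}
{\small
\paragraph{Abstract}
Consider a random walk in i.i.d.\ Dirichlet environment on $\Z^d$, $d\ge2$, with bounded jumps. We prove that, in any direction making an acute angle with the mean drift, the probability of ever backtracking by a distance $L$ is exponentially small in $L$. Sznitman's condition (T) therefore holds whenever the drift is non-zero. This strengthens the directional transience of~\cite{To15} and proves a conjecture of Bouchet, Ram\'irez and Sabot~\cite{BRS}. For nearest-neighbour walks with non-zero drift, it follows that ballisticity is equivalent to $\kappa>1$ in dimension two as well, and that the quenched invariance principle holds in every dimension $d\ge2$ when $\kappa>2$, where $\kappa$ is the usual trapping exponent.
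\par}

\section{Introduction}

\paragraph{Presentation of the model.}
Fix $d\ge2$, a finite set of steps $\V\subset\Z^d\setminus\{0\}$ that generates the group $\Z^d$, and positive weights $(\alpha_v)_{v\in\V}$. The \emph{nearest-neighbour case} is $\V=\{\pm\vec e_1,\dots,\pm\vec e_d\}$. Set
\[
\Sigma=\sum_{v\in\V}\alpha_v,\qquad \drift=\frac1\Sigma\sum_{v\in\V}\alpha_v\,v .
\]
Under $\bP$, the probability vectors $\omega_x=(\omega_x(v))_{v\in\V}$, $x\in\Z^d$, are independent and have the Dirichlet law with parameters $(\alpha_v)_{v\in\V}$. The quenched law $P_x^\omega$ is that of the Markov chain $(X_n)_{n\ge0}$ which starts at $x$ and jumps from $y$ to $y+v$ with probability $\omega_y(v)$. The annealed law $P_x=\bE[P_x^\omega(\cdot)]$ is also that of the oriented-edge linearly reinforced walk. The origin is denoted by $o$, so that $\drift$ is the mean of $X_1$ under $P_o$. An edge is a pair $e=(\tl e,\hd e)=(x,x+v)$ with $v\in\V$, and we write $\alpha_e=\alpha_v$ and $\omega_e=\omega_x(v)$.

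Sznitman's \emph{condition (T) in direction} $\vecu\ne\vec0$ (see~\cite{Sz01,Sz02}) asks that, for all $\vecu'$ in a neighbourhood of $\vecu$ and all $\beta>0$,
\[
\limsup_{L\to\infty}\frac1L\log P_o\big(X\text{ does not reach }\{x\cdot\vecu'\ge L\}\text{ before }\{x\cdot\vecu'\le-\beta L\}\big)<0 .
\]
Condition (T$'$) is the weaker requirement of a decay like $e^{-L^\gamma}$ for every $\gamma<1$.

\paragraph{Context.}
Tournier~\cite{To15}, extending~\cite{ST11}, showed that $X_n\cdot\vecu\to+\infty$ with positive probability for every rational $\vecu$ such that $\vecu\cdot\drift>0$. With the help of 0-1 laws, he deduced that the asymptotic direction is that of $\drift$; see also~\cite{Sl} for bounded jumps. These results give no rate of decay for the probability of backtracking.

In the nearest-neighbour case, such rates were known in two regimes. Kalikow's condition, hence (T), holds when $\sum_i|\alpha_{\vec e_i}-\alpha_{-\vec e_i}|>1$~\cite{ES06,To09}. Condition (T$'$) holds when one weight is small enough in terms of the others~\cite{BRS}. Bouchet, Ram\'irez and Sabot~\cite{BRS} conjectured that (T$'$) holds exactly when $\drift\ne\vec0$, and the question is raised again in~\cite{BSS}. In dimension $d\ge3$, invariant measures for the environment seen from the particle made it possible to characterize ballisticity~\cite{Sa13} and to describe the sub-ballistic regime~\cite{Bo13,Po19} without (T). That approach gives neither the planar case nor a central limit theorem.

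Recently, almost sure directional transience was shown to imply ballisticity in uniformly elliptic i.i.d.\ environments with $d\ge2$~\cite{OAI}. Dirichlet environments are not uniformly elliptic, and the implication fails for them when the weights are small.

\subsection{Backtracking and condition (T)}

\begin{thm}\label{thm:main}
Let $\vecu\in\R^d$ satisfy $\vecu\cdot\drift>0$. There are constants $c,C>0$ such that
\[
P_o\Big(\inf_{n\ge0}X_n\cdot\vecu\le-L\Big)\le Ce^{-cL}\qquad\text{for all }L\ge0 .
\]
Moreover, $X_n\cdot\vecu\to+\infty$, $P_o$-a.s.
\end{thm}

\begin{coroll}\label{cor:T}
If $\drift\ne\vec0$, condition (T) holds in direction $\vecu$ if and only if $\vecu\cdot\drift>0$, and $X_n/\|X_n\|\to\drift/\|\drift\|$, $P_o$-a.s. In the nearest-neighbour case, (T) holds in some direction if and only if $\drift\neq\vec0$, and the same is true of (T$'$).
\end{coroll}

\paragraph{Remarks.}
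\begin{itemize}
\item The exponential order is optimal. If some $v\in\V$ has $v\cdot\vecu<0$, the walk starts with $j$ steps equal to $v$ with probability $(\alpha_v/\Sigma)^j$. We do not obtain an explicit value of $c$.
\item The only substantial input in the proof of Theorem~\ref{thm:main} is Sabot's time reversal property. In particular, the asymptotic direction is recovered without a directional 0-1 law.
\end{itemize}

\subsection{Speed and fluctuations}

In the nearest-neighbour case, the strength of finite traps is measured by
\[
\kappa=2\Sigma-\max_{1\le i\le d}(\alpha_{\vec e_i}+\alpha_{-\vec e_i}).
\]
Theorem~\ref{thm:main} supplies the hypothesis that was missing in the limit theorems of~\cite{BRS,BSS}.

\begin{coroll}\label{cor:speed}
Consider the nearest-neighbour case, with $d\ge2$ and $\drift\ne\vec0$.
\begin{itemize}
\item[(a)] If $\kappa>1$, then $X_n/n$ converges $P_o$-a.s.\ to a deterministic positive multiple $\vec v$ of $\drift$.
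\item[(b)] If $\kappa\le1$, then $X_n/n\to\vec0$ and $\log\|X_n\|/\log n\to\kappa$, $P_o$-a.s.
\item[(c)] If $\kappa>2$, then $\big(n^{-1/2}(X_{\lfloor nt\rfloor}-nt\vec v)\big)_{t\ge0}$ converges in law to a non-degenerate Brownian motion, both under $P_o$ and under $P_o^\omega$ for $\bP$-a.e.\ $\omega$.
\end{itemize}
\end{coroll}

\paragraph{Remarks.}
\begin{itemize}
\item Outside the two regimes recalled above, (a) and the exponent in (b) are new for $d=2$, and (c) is new for every $d\ge2$. The vanishing of the speed in (b) goes back to~\cite{To09}.
\item Nothing is proved here about recurrence when $d=2$ and $\drift=\vec0$, or about limit laws when $\kappa\le2$.
\end{itemize}

\section{Proof of Theorem~\ref{thm:main}: Exponential backtracking estimate}

Time reversal shows that walks started from a long segment cannot concentrate on a few sites. We deduce that every such segment contains a site from which the walk has a fair chance to go far ahead (Section~\ref{sec:escape}). Time reversal also provides a locally regular invariant measure, and an energy estimate for this measure shows that the walk cannot avoid those sites (Section~\ref{sec:hit}). This gives a box estimate (Section~\ref{sec:box}), which a renormalization makes exponential (Section~\ref{sec:exp}).

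Any $\vecu$ with $\vecu\cdot\drift>0$ is a positive linear combination of finitely many primitive integer vectors with the same property, and both conclusions of the theorem pass to such combinations. A primitive vector is the first row of a matrix in $GL_d(\Z)$, and this matrix maps our walk to another walk of the same class. We may therefore assume that
\[
\vecu=\vec e_1,\qquad \drift\cdot\vec e_1>0 .
\]

We write $x=(x_1,x^\perp)$ and call $x_1$ the \emph{level} of $x$. The sup norm is $|\cdot|$, and $B(x,R)$ is the corresponding closed ball of $\Z^d$. The exit time and the hitting time of a set $A$ are $T_A$ and $H_A$. The slab $S_L=\{0\le x_1<L\}$ can be left \emph{on the right} (at a level $\ge L$) or \emph{on the left}. Let $b=\max_{v\in\V}|v|$, and fix a step $v_*\in\V$ whose level $r\ge1$ is maximal. Steps $v_*$ have positive probability, so the walk leaves every finite set. Since $\omega_o(v_*)$ has a Beta law, Jensen's inequality gives, with $t_0=\alpha_{v_*}/2$,
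\begin{equation}\label{eq:ell}
\bE\Big[\prod_{0\le j<L}\omega_{x+jv_*}(v_*)^{-t}\Big]\le e^{CtL},\qquad 0\le t\le t_0 .
\end{equation}
Constants $c,C$ may change from line to line, and scale parameters are always taken large enough. Events indexed by $k$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(k^{-M})$ for every $M$. This property is preserved by intersecting polynomially many translates.

\subsection{Time reversal}

We use the following result of Sabot~\cite{Sa11} (see also~\cite{ST11}). Take a finite, strongly connected directed graph whose incoming and outgoing weights have the same sum at each vertex. Let $\omega$ be a Dirichlet environment with these weights, and $\pi$ an invariant measure for $\omega$. Then the vectors $(\pi(\tl e)\omega_e/\pi(x))_{e:\hd e=x}$, indexed by the vertices $x$, are independent and Dirichlet with parameters $(\alpha_e)_{e:\hd e=x}$. Parallel edges are allowed, since they can be subdivided.

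For a finite set $A\subset\Z^d$, let $\partial^-A$ and $\partial^+A$ be the sets of edges entering and leaving $A$. Let $\gamma_e$, $e\in\partial^-A$, be independent Gamma variables with shapes $\alpha_e$ and scale $1$, independent of $\omega$. Define
\[
\pi(x)=\sum_{e\in\partial^-A}\gamma_e\,E^\omega_{\hd e}\big[\#\{n<T_A:X_n=x\}\big],\qquad x\in A .
\]
Put $J_e=\pi(\tl e)\omega_e$ if $\tl e\in A$, and $J_e=\gamma_e$ if $e\in\partial^-A$. Then $\pi$ is positive and
\begin{equation}\label{eq:inv}
\sum_{e:\tl e=x}J_e=\pi(x)=\sum_{e:\hd e=x}J_e,\qquad x\in A .
\end{equation}
For $\hd e\in A$, set $\check\omega_e=J_e/\pi(\hd e)$.

\begin{lemma}\label{lem:rev}
The vectors $(\check\omega_e)_{e:\hd e=x}$, $x\in A$, are independent and Dirichlet with parameters $(\alpha_e)_{e:\hd e=x}$. The variables
\[
J_f=\sum_{e\in\partial^-A}\gamma_e\,P^\omega_{\hd e}(X\text{ leaves }A\text{ through }f),\qquad f\in\partial^+A,
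\]
are independent Gamma variables with shapes $\alpha_f$. In particular,
\begin{equation}\label{eq:flux}
\sum_{e\in\partial^-A}\alpha_e\,P_{\hd e}(X\text{ leaves }A\text{ through }f)=\alpha_f .
\end{equation}
\end{lemma}

\begin{proof}
Merge $A^c$ into one vertex $\partial$, keeping the edges that have an endpoint in $A$. The graph is strongly connected (follow $v_*$) and its weights are balanced. Let $\gamma=\sum_e\gamma_e$, and use $(\gamma_e/\gamma)_e$ as transition probabilities at $\partial$. This gives a Dirichlet environment independent of $\gamma$, for which $\pi$, extended by $\pi(\partial)=\gamma$, is invariant. Time reversal gives the first claim. It also shows that $(J_f/\gamma)_{f\in\partial^+A}$ is Dirichlet and independent of $\gamma$. Since $\gamma$ is a Gamma variable with shape $\sum_{f\in\partial^+A}\alpha_f$, the second claim follows.
\end{proof}

Let $g(y)=P_y^\omega(X_n\cdot\vec e_1\ge y_1\text{ for all }n)$. The positivity in the next lemma is the estimate of~\cite{To15}; we derive it from~\eqref{eq:flux}.

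\begin{lemma}\label{lem:ann}
We have $p_0:=\bE[g(o)]>0$. Furthermore, for $L\ge b$, $W\ge1$ and $0\le y_1<r$,
\begin{equation}\label{eq:lat0}
P_y\Big(\max_{n<T_{S_L}}|X_n^\perp-y^\perp|>W\Big)\le CL/W .
\end{equation}
Almost surely, the walk leaves $S_L$ from any starting point.
\end{lemma}

\begin{proof}
Let $A=S_L\cap\{|x^\perp|\le N\}$. The edges from $A$ to $S_L\setminus A$ have total weight at most $CL(N+1)^{d-2}$. The set $A$ contains $(2N+1)^{d-1}$ sites $y'$ at level $y_1$, and each edge $(y'-v_*,y')$ enters $A$. So~\eqref{eq:flux} with $N=\lfloor W/2\rfloor$ gives~\eqref{eq:lat0}. Letting $W\to\infty$ shows that the walk leaves $S_L$ when it starts at such a site $y$. Any other site of $S_L$ is reached from one of these by steps $v_*$, which proves the last claim.

The total weight of the edges from $\{x_1<0\}$ to $A$ exceeds that of the edges from $A$ to $\{x_1<0\}$ by $(2N+1)^{d-1}\Sigma\,\drift\cdot\vec e_1$. Hence, by~\eqref{eq:flux},
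\[
\sum_{e\in\partial^-A:\ \tl e\cdot\vec e_1<0}\alpha_e\,P_{\hd e}(X_{T_A}\cdot\vec e_1\ge L)\ \ge\ (2N+1)^{d-1}\Sigma\,\drift\cdot\vec e_1-CL(N+1)^{d-2}.
\]
The starting points have levels in $[0,r)$. Letting $N$ and then $L$ tend to infinity, we get $P_o(X_n\cdot\vec e_1>-r\text{ for all }n)>0$. Finally, $g(o)\ge\omega_o(v_*)P^\omega_{v_*}(X_n\cdot\vec e_1>0\text{ for all }n)$, so $p_0>0$.
\end{proof}

\subsection{Every long segment contains an escape site}\label{sec:escape}

Fix $\varepsilon\in(0,1)$, to be chosen in Section~\ref{sec:box}, and set
\[
m=\lfloor k^\varepsilon\rfloor,\qquad I_m=\{j\vec e_2:0\le j<m\},\qquad \mathcal Q_k=S_{2k}\cap\{|x^\perp|\le k^4\}.
\]
Call $y$ an \emph{escape site} if, with $P_y^\omega$-probability at least $1/m$, the walk leaves $y+\mathcal Q_k$ at a level $\ge y_1+2k$.

\begin{prop}\label{prop:escape}
W.o.p., $I_m$ contains an escape site.
\end{prop}

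The proof iterates over the levels at which the surviving mass drops. An iteration of this kind is used in~\cite[Section~2]{OAI} to get a small negative moment of $g$ under uniform ellipticity. Here Lemma~\ref{lem:rev} keeps the mass spread out, so that each drop has vanishing probability.

\begin{proof}
\emph{Step 1: spread-out measures.}
Let $g_k(y)$ be the $P_y^\omega$-probability of leaving $y+(S_{2k}\cap\{|x^\perp|\le k^2\})$ at a level $\ge y_1+2k$. By Lemma~\ref{lem:ann}, $g_k(o)\to g(o)$ in $L^1(\bP)$. For fixed $j$, the field $g_j$ is stationary with finite range of dependence. So, for any deterministic probability measure $\mu$ on $\Z^d$ with atoms at most $m^{-1/4}$,
\[
\bE\Big|\sum_y\mu(y)g_k(y)-\bE[g_j(o)]\Big|\le\bE|g_k(o)-g_j(o)|+C_j\,m^{-1/8}.
\]
Taking the supremum over these $\mu$, and letting $k$ and then $j$ tend to infinity, we obtain
\begin{equation}\label{eq:eta}
\eta_k:=\sup_\mu\bP\Big(\sum_y\mu(y)g_k(y)<\frac{p_0}2\Big)\longrightarrow0 .
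\end{equation}

\emph{Step 2: first passage measures.}
For $0\le i\le2k$, let $A_i=\{x\in S_i:|x^\perp|\le2k^2(x_1+1)\}$ and
\[
\nu_i(z)=\mathbf 1_{\{z_1\ge i\}}\sum_{y\in I_m}P_y^\omega(X_{T_{A_i}}=z),\qquad M_i=\sum_z\nu_i(z).
\]
Then $M_0=m$, the sequence $(M_i)$ is non-increasing, and $\nu_i$ is measurable with respect to $\F_i=\sigma(\omega_x:x_1<i)$. Sites in the support of $\nu_i$ satisfy $|z^\perp|\le2k^2i+k$. A path counted in $g_k(z)$ from such a site therefore stays in $A_{2k}$ until it reaches a level $\ge2k$. By the Markov property,
\begin{equation}\label{eq:mass}
M_{2k}\ge\sum_z\nu_i(z)g_k(z),\qquad M_{i+1}\ge\sum_z\nu_i(z)\omega_z(v_*)\quad(i<2k).
\end{equation}
For $z_1\ge i$, the variables $g_k(z)$ and $\omega_z(v_*)$ are jointly independent of $\F_i$.

Apply Lemma~\ref{lem:rev} to $A_i$, $i\ge1$. For $z_1\ge i$, the sum $\sum_{y\in I_m}\gamma_{(y-v_*,y)}P_y^\omega(X_{T_{A_i}}=z)$ is at most $\sum_{f\in\partial^+A_i:\hd f=z}J_f$, which is a Gamma variable with shape at most $\Sigma$. Jensen's inequality, conditionally on $\omega$, gives
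\[
\bE\big[\exp(\alpha_{v_*}\nu_i(z)/2)\big]\le2^\Sigma .
\]
Hence, w.o.p., all atoms of all the $\nu_i$ are at most $m^{1/4}$.

Call $i$ \emph{regular} if $M_i\ge m^{1/2}$ and the atoms of $\nu_i$ are at most $m^{1/4}$. This event belongs to $\F_i$. Let $\delta=\frac12\bE[\omega_o(v_*)]$. If $i<2k$ is regular, then \eqref{eq:mass} and Hoeffding's inequality give $\bP(M_{i+1}<\delta M_i\mid\F_i)\le\exp(-2\delta^2m^{1/4})$. So the following event $G$ holds w.o.p.: all atoms are at most $m^{1/4}$, and $M_{i+1}\ge\delta M_i$ for each regular $i<2k$.

\emph{Step 3: iteration.}
Let $a=\delta p_0/4$, and let $j_0$ be the largest integer such that $\delta a^{j_0}m\ge m^{1/2}$. Then $j_0\ge c\log k$. For $j\ge1$, define the stopping times and events
\[
\sigma_j=\inf\{i\le2k:M_i\le a^jm\},\qquad R_j=\{\sigma_j<\infty,\ \sigma_j\text{ is regular},\ M_{\sigma_j}\ge\delta a^jm\}.
\]
On $R_j$, by \eqref{eq:eta} and \eqref{eq:mass}, we have $M_{2k}\ge\frac{p_0}2M_{\sigma_j}>a^{j+1}m$ with conditional probability at least $1-\eta_k$ given $\F_{\sigma_j}$. In that case $\sigma_{j+1}=\infty$. Therefore
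\[
\bP(R_1\cap\dots\cap R_{j_0})\le\eta_k^{\,j_0-1},
\]
which is $O(k^{-M})$ for every $M$.

On $G\cap\{M_{2k}<1\}$, all these events occur. Indeed, for $j\le j_0$ we have $1\le\sigma_j<\infty$ and $M_{\sigma_j-1}>a^jm\ge m^{1/2}$. Thus $\sigma_j-1$ is regular and $M_{\sigma_j}\ge\delta a^jm\ge m^{1/2}$. We conclude that $M_{2k}\ge1$ w.o.p. Some $y\in I_m$ then contributes at least $1/m$ to $M_{2k}$, and it is an escape site because $A_{2k}\subset y+\mathcal Q_k$.
\end{proof}

\subsection{The walk cannot avoid a dense set}\label{sec:hit}

The escape sites depend on the environment in a complicated way, so we need an estimate that holds for all target sets simultaneously.

\begin{prop}\label{prop:hit}
There is an integer $K$, depending only on the steps and weights, with the following property. Let $\ell=m^K$ and $B=B(o,\ell)$. W.o.p.\ as $m\to\infty$, every set $\Tg\subset\Z^d$ that meets $x+I_m$ for all $x\in B$ satisfies
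\[
P_o^\omega(H_\Tg\le T_B)\ge1/2 .
\]
\end{prop}

\begin{proof}
In this proof, \emph{paths} may use edges in either direction. We use $\pi$, $J$ and $\check\omega$ for the set $A=B(o,C\ell)$, with $C$ so large that all the flows below are supported on edges inside $A$.

\emph{Step 1: comparing values of $\pi$.}
We use flows of small energy, as in~\cite{Sa11,Sa13}. If $|x-y|\le R$ with $R\ge2$, there is a real function $\theta=\theta^{x,y,R}$ on the edges inside $B(x,CR)$ such that
\[
\sum_e\theta_e\big(F(\hd e)-F(\tl e)\big)=F(y)-F(x)\ \text{ for all }F,\qquad \max_e|\theta_e|\le C,\qquad\sum_e\theta_e^2\le C\log R .
\]
To get it, take the unit current flow from $x$ to $y$ in the nearest-neighbour cube $B(x,R)$. It is bounded by $1$, and its energy is the effective resistance, which is $O(\log R)$ since $d\ge2$. Then replace each unit step $\vec e_i$ by a fixed path with steps in $\pm\V$.

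For an edge inside $A$, the variables $\omega_e$ and $\check\omega_e$ have the same Beta law. Let $\xi_e$ and $\check\xi_e$ be their centred logarithms. Then $\log\pi(\hd e)-\log\pi(\tl e)=\xi_e-\check\xi_e$, so that
\begin{equation}\label{eq:logpi}
\log\pi(y)-\log\pi(x)=\theta\cdot\xi-\theta\cdot\check\xi .
\end{equation}
For small $|t|$ we have $\bE[e^{t\xi_e}]\le e^{Ct^2}$. The $\xi_e$, grouped by the tail of $e$, are independent. By Lemma~\ref{lem:rev}, so are the $\check\xi_e$, grouped by the head of $e$. H\"older's inequality within each group, followed by Markov's inequality, gives
\begin{equation}\label{eq:tail}
\bP(|\theta\cdot\xi|>t)+\bP(|\theta\cdot\check\xi|>t)\le4R^Ce^{-ct},
\end{equation}
with constants that do not depend on $A$. In particular, w.o.p.,
\begin{equation}\label{eq:crude}
\max_B\pi\le e^m\min_B\pi .
\end{equation}

\emph{Step 2: good sites.}
Choose $\rho=c_0m$, with $c_0$ an integer, so that every $x$ is joined to each point of $x+I_m$ by a self-avoiding path in $B(x,\rho)$ with at most $\rho$ steps. A site $x\in B$ is \emph{bad of the first kind} if $|\theta^{x,y,\rho}\cdot\xi|>K_1\log m$ for some $y\in B(x,\rho)$, or if $\omega_e<m^{-K_1}$ for some edge with tail in $B(x,\rho)$. It is \emph{bad of the second kind} if $|\theta^{x,y,\rho}\cdot\check\xi|>K_1\log m$ for some $y\in B(x,\rho)$. The other sites of $B$ are \emph{good}.

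By \eqref{eq:tail} and the polynomial lower tail of Beta laws, we can fix an integer $K_1$, independent of $K$, such that each kind of badness has probability at most $m^{-2d-1}$. We then set
\[
K_2=3K_1+d+2,\qquad K=K_2+7 .
\]
By \eqref{eq:logpi}, a good site $x$ satisfies
\begin{equation}\label{eq:good}
J_e\ge m^{-3K_1}\pi(x)\qquad\text{whenever }\tl e\in B(x,\rho).
\end{equation}

Badness of a given kind is independent at sites whose mutual distances exceed $Cm$. Fix an integer $j$. For large $m$, a path of bad sites with diameter at least $m^2$ contains $j$ sites that are separated in this way, are bad of the same kind, and lie in a ball of radius $m^2$ centred in $B$. The probability that such sites exist is at most $2|B|(Cm^{2d}\,m^{-2d-1})^j$. As $j$ is arbitrary, w.o.p.,
\begin{equation}\label{eq:perc}
\text{every path in $B$ with diameter at least $m^2$ contains a good site.}
\end{equation}
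From now on we assume \eqref{eq:crude} and \eqref{eq:perc}, and the argument is deterministic.

Let $D(y)$ be the least number of good sites on a path from $o$ to $y$, endpoints included, and let $U_j=\{D\le j\}$. The values of $D$ at the two ends of an edge differ by at most $1$. By \eqref{eq:perc}, a path from $o$ that leaves $B(o,\ell/2)$ contains at least $c\ell/m^2$ good sites. Hence
\[
o\in U_j\subset B(o,\ell/2)\qquad\text{for }1\le j\le j_*:=m^{K-3}.
\]
For such $j$, let $F_j$ be the set of heads of the edges of $\partial^+U_j$. By the definition of $D$, every $y\in F_j$ is good and has $D(y)=j+1$.

\emph{Step 3: decay of the energy.}
Let $\Tg$ be as in the statement, and set
\[
\phi(x)=P_x^\omega(T_B<H_\Tg),\qquad \En_j=\sum_{e:\tl e\in U_j}J_e\big(\phi(\hd e)-\phi(\tl e)\big)^2 .
\]
At each $x\in B$, the function $\phi$ either vanishes or is harmonic. In both cases,
\[
\sum_{e:\tl e=x}\omega_e\big(\phi(\hd e)-\phi(x)\big)^2=\sum_{e:\tl e=x}\omega_e\,\phi(\hd e)^2-\phi(x)^2 .
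\]
Multiply by $\pi(x)$, sum over $U_j$ and use \eqref{eq:inv}. This gives
\begin{equation}\label{eq:cacc}
\En_j=\sum_{e\in\partial^+U_j}J_e\,\phi(\hd e)^2-\sum_{e\in\partial^-U_j}J_e\,\phi(\hd e)^2\le\sum_{y\in F_j}\pi(y)\phi(y)^2 .
\end{equation}

Let $w=\rho+1$ and $w\le j\le j_*-w$. Join each $y\in F_j$ to a point of $\Tg\cap(y+I_m)$ by a path $\Gamma_y$ as in Step~2. Since $\phi$ vanishes on $\Tg$, the Cauchy--Schwarz inequality and \eqref{eq:good} give
\[
\pi(y)\phi(y)^2\le\rho\,m^{3K_1}\sum_{e\in\Gamma_y}J_e\big(\phi(\hd e)-\phi(\tl e)\big)^2 .
\]
The edges of $\Gamma_y$ have their tails in $U_{j+w}\setminus U_{j-w}$, and each edge is used for at most $(2\rho+1)^d$ sites $y$. Therefore
\begin{equation}\label{eq:poinc}
\sum_{y\in F_j}\pi(y)\phi(y)^2\le m^{K_2}\big(\En_{j+w}-\En_{j-w}\big).
\end{equation}
As $\En_{j-w}\le\En_j$, the bounds \eqref{eq:cacc} and \eqref{eq:poinc} imply $(1+m^{-K_2})\En_{j-w}\le\En_{j+w}$. We apply this for $j=3w,5w,\dots$, that is, at least $cm^{K_2+3}$ times, and get
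\[
\En_{2w}\le e^{-m^2}\En_{j_*}\le e^{-m^2}|B|\max_B\pi .
\]
By \eqref{eq:poinc} with $j=w$ and by \eqref{eq:crude}, every $y\in F_w$ has $\phi(y)^2\le m^{K_2}|B|e^{m-m^2}\le1/4$. The Markov property at time $T_{U_w}$ then gives $\phi(o)\le1/2$.
\end{proof}

\subsection{A box estimate}\label{sec:box}

Let $\mathcal B_k=\{|x_1|<k,\ |x^\perp|\le k^5\}$.

\begin{prop}\label{prop:box}
W.o.p.,
\begin{align}
P_o^\omega\big(X_{T_{\mathcal B_k}}\cdot\vec e_1\ge k\big)&\ge1-e^{-\sqrt k},\label{eq:boxa}\\
P_o^\omega(X\text{ leaves }S_k\text{ on the right})&\ge e^{-k^{2/5}}.\label{eq:boxb}
\end{align}
\end{prop}

\begin{proof}
Take $\varepsilon=1/(3K+3)$, so that $m\ell\le k^{1/3}$, and let $\Tg$ be the set of escape sites. We may assume that the conclusions of Propositions~\ref{prop:escape} and~\ref{prop:hit} hold after every translation by a vector of $B(o,k^6)$.

An \emph{attempt} from $x$ consists of running the walk until $H_\Tg\wedge T_{B(x,\ell)}$ and then, if it stands at an escape site $y$, until it leaves $y+\mathcal Q_k$. The attempt \emph{succeeds} if this second stage takes place and ends at a level $\ge y_1+2k$. From any $x\in\mathcal B_k$, the probability of success is at least $1/(2m)$. During an attempt, the level stays at least $x_1-\ell-2b$ and the lateral displacement is at most $2k^4$.

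Perform $N=\lfloor k/(3\ell)\rfloor$ consecutive attempts, starting from $o$. Throughout them, the level stays above $-k$ and $|X^\perp|\le k^5$. So the walk can only leave $\mathcal B_k$ at a level $\ge k$, and one success forces it to do so. Since $(1-1/(2m))^N\le e^{-\sqrt k}$, this proves \eqref{eq:boxa}.

For \eqref{eq:boxb}, let the walk make $\lceil2k^{1/3}\rceil$ steps $v_*$ and then one successful attempt. By \eqref{eq:ell} and Markov's inequality, the quenched probability of the initial steps is w.o.p.\ at least $2me^{-k^{2/5}}$.
\end{proof}

For a slab $S=\{i\le x_1<i+L\}$ and $x\in S$, let
\[
\lambda_S(x)=P_x^\omega\Big(\max_{n\le T_S}|X_n^\perp-x^\perp|>L^9\Big).
\]

\begin{lemma}\label{lem:lat}
For large $L$, we have $\bE[\lambda_S(x)]\le e^{-L^2}$ for all $x\in S$.
\end{lemma}

\begin{proof}
Let $N=\lfloor L^4/5\rfloor$ and consider the shells $\{z\in S:4jL^5\le|z^\perp-x^\perp|<4jL^5+b\}$, $1\le j\le N+1$. Call a shell \emph{fine} if \eqref{eq:boxa}, with $k=L$, holds after translation to each of its sites. These events are independent, and each has probability at least $1/2$. On the event defining $\lambda_S(x)$, the walk visits all the shells in order before leaving $S$. From a fine shell, it leaves $S$ before reaching the next shell with probability at least $1/2$. Hence $\bE[\lambda_S(x)]\le(3/4)^N\le e^{-L^2}$.
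\end{proof}

\subsection{Renormalization}\label{sec:exp}

We compare the walk with a one-dimensional chain, in the spirit of Sznitman's effective criterion~\cite{Sz02}. In uniformly elliptic environments, the passage from (T$'$) to (T) is due to Guerra and Ram\'irez~\cite{GR}. We give an argument that needs only \eqref{eq:ell}.

Let $S$ be a slab of width $L\ge b$. Its \emph{left} and \emph{right entrances} are the sites of its first $b$ and last $b$ levels. Let $p_S(z)$ and $q_S(z)=1-p_S(z)$ be the $P_z^\omega$-probabilities of leaving $S$ on the right and on the left. For $0<s\le\min(1/2,t_0/4)$, define
\[
f_s(L)=\sup_{z,z'}\bE\big[(q_S(z)/p_S(z'))^s\big],
\]
where $z$ ranges over right entrances and $z'$ over left entrances. For a finite set $Z\subset\Z^{d-1}$, let $\bar q_S$ be the maximum of $q_S$ over the right entrances with lateral coordinate in $Z$. Let $\bar p_S$ be the minimum of $p_S$ over the left entrances with lateral coordinate in $Z$.

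\begin{lemma}\label{lem:concat}
Let $L\ge b$ and $N\ge2$, with $NL$ larger than a constant independent of $s$. Then
\[
f_s(NL)\le2\sup_Z\bE\big[(\bar q_{S_L}/\bar p_{S_L})^s\big]^N+2e^{-s(NL)^2/2},
\]
where $Z$ ranges over the unions of two cubes of radius $(NL)^9$.
\end{lemma}

\begin{proof}
Cut $S=S_{NL}$ into consecutive slabs $S^1,\dots,S^N$ of width $L$. Fix a right entrance $z$ and a left entrance $z'$ of $S$. Let $Z$ be the union of the cubes of radius $(NL)^9$ centred at $z^\perp$ and $z'^\perp$, and write $p_i=\bar p_{S^i}>0$ and $q_i=\bar q_{S^i}<1$.

Consider the following chain, whose states $(i,+)$ and $(i,-)$ stand for entering $S^i$ from the left and from the right. From $(i,+)$ it moves to $(i+1,+)$ with probability $p_i$, and otherwise to $(i-1,-)$. From $(i,-)$ it moves to $(i-1,-)$ with probability $q_i$, and otherwise to $(i+1,+)$. It is absorbed at $(0,-)$ and $(N+1,+)$. Let $V$ be the probability of absorption at $(0,-)$, and put $\delta_i=V(i-1,-)-V(i+1,+)$. The one-step equations read
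\[
V(i-1,-)-V(i,+)=p_i\delta_i,\qquad V(i,-)-V(i+1,+)=q_i\delta_i .
\]
Thus $p_{i+1}\delta_{i+1}=q_i\delta_i$. Also $\hat p:=1-V(1,+)=p_1\delta_1$ is positive, and $\hat q:=V(N,-)=q_N\delta_N$. It follows that all the $\delta_i$ are non-negative and that
\begin{equation}\label{eq:prod}
\hat q/\hat p=\prod_{i=1}^Nq_i/p_i .
\end{equation}

Observe the walk each time it changes slab, and evaluate $V$ at the corresponding state. Since $\delta_i\ge0$, this is a supermartingale as long as the lateral coordinate stays in $Z$. Therefore
\begin{equation}\label{eq:super}
q_S(z)\le\hat q+\lambda_S(z),\qquad p_S(z')\ge\hat p-\lambda_S(z').
\end{equation}
If $\lambda_S(z')\le p_S(z')$, then $\hat p\le2p_S(z')$. Otherwise, $1/p_S(z')\le\lambda_S(z')/p_S(z')^2$. In both cases,
\[
\frac{q_S(z)}{p_S(z')}\le2\,\frac{\hat q}{\hat p}+\frac{\lambda_S(z)+\lambda_S(z')}{p_S(z')^2}.
\]
Raise this to the power $s$ and take expectations. The factors in \eqref{eq:prod} are i.i.d. By the Cauchy--Schwarz and Jensen inequalities, Lemma~\ref{lem:lat} and \eqref{eq:ell}, each of the two error terms contributes at most $e^{-s(NL)^2+CsNL}$.
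\end{proof}

\paragraph{The initial scale.}
Apply the lemma with $L=k$, $N=k^2$ and $s=1/k$. The sets $Z$ have polynomial size in $k$. We use \eqref{eq:boxa} at scale $k-b$ at the right entrances, and \eqref{eq:boxb} at the left entrances. This shows that w.o.p., uniformly in $Z$,
\[
\bar q_{S_k}/\bar p_{S_k}\le e^{-\sqrt{k-b}+k^{2/5}}\le e^{-\sqrt k/2}.
\]
By \eqref{eq:ell}, $\bE[\bar p_{S_k}^{\,-2s}]$ is at most polynomial in $k$. Using the Cauchy--Schwarz inequality on the exceptional event, we get
\[
\bE\big[(\bar q_{S_k}/\bar p_{S_k})^s\big]\le e^{-1/(2\sqrt k)}+O(1/k)\le e^{-1/(3\sqrt k)}.
\]
Hence $f_s(k^3)\le e^{-k}$ for large $k$. We now fix a large $k$, keep $s=1/k$, and set $L_j=2^jk^3$.

\paragraph{Doubling.}
For $N=2$, at most $L^{9d}$ entrances on each side have their lateral coordinate in $Z$. Bounding a maximum by a sum, we obtain
\[
f_s(2L)\le2L^{36d}f_s(L)^2+2e^{-2sL^2},\qquad L\ge k^3 .
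\]
Put $u_j=L_j^{40d}f_s(L_j)$. Since $sL_j^2\ge L_j$ and $k$ is large, we have $u_0\le e^{-1}$ and $u_{j+1}\le\frac12u_j^2+\frac12e^{-2^{j+1}}$. By induction, $u_j\le e^{-2^j}$. Thus
\begin{equation}\label{eq:fexp}
f_s(L_j)\le e^{-L_j/k^3},\qquad j\ge0 .
\end{equation}

\paragraph{End of the proof.}
Let $L=L_j$, let $S=S^1\cup S^2$ be a slab of width $2L$ cut in two halves, and let $x$ be a left entrance of $S^2$. Use the chain above with $N=2$ and with $Z$ the cube of radius $(2L)^9$ centred at $x^\perp$. We have $V(2,+)=(1-p_2)\delta_2\le q_1/p_2$. As in \eqref{eq:super}, this gives
\[
q_S(x)\le\min(1,q_1/p_2)+\lambda_S(x)\le(q_1/p_2)^s+\lambda_S(x).
\]
In the definition of $f_s(L)$, average over the translates $z'+t\vec e_2$, $t\in\mathbb N$. The $L^1$ ergodic theorem shows that $\bE[q_{S_L}(z)^s]\,\bE[p_{S_L}(z')^{-s}]\le f_s(L)$. Since $q_1$ and $p_2$ are independent, $\bE[(q_1/p_2)^s]\le L^{18d}f_s(L)$. With \eqref{eq:fexp} and Lemma~\ref{lem:lat}, we conclude that
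\begin{equation}\label{eq:slab}
\bE[q_S(x)+\lambda_S(x)]\le Ce^{-cL_j}.
\end{equation}

Now fix $j$ and start the walk at $o$. For $i\ge j$, \emph{stage $i$} runs until the walk leaves $\{-L_j\le x_1<2L_i-L_j\}$. It \emph{succeeds} if the exit is on the right and the lateral displacement during the stage is at most $(2L_i)^9$. If stages $j,\dots,i-1$ succeed, then stage $i$ starts at a left entrance of the right half of its slab, and this point belongs to a deterministic set of at most $L_i^{9d}$ sites. By the quenched Markov property, a union bound over these sites and \eqref{eq:slab},
\[
P_o\Big(\inf_nX_n\cdot\vec e_1<-L_j\Big)\le P_o(\text{some stage fails})\le\sum_{i\ge j}CL_i^{9d}e^{-cL_i}\le C'e^{-c'L_j}.
\]
Since $L_{j+1}=2L_j$, this proves the bound of the theorem.

Finally, apply this bound at each possible starting point of stage $i$, for a drop of $L_i/2$ levels, and use the Borel--Cantelli lemma. On the event that all stages succeed, almost surely, for all large $i$ the level stays above $L_i/2-L_j$ from stage $i$ on. So $X_n\cdot\vec e_1\to+\infty$ on this event, whose probability tends to $1$ as $j\to\infty$.\qed

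\section{Proof of Corollary~\ref{cor:T}: Condition (T) and direction}

The half-space $\{\vecu:\vecu\cdot\drift>0\}$ is open, so Theorem~\ref{thm:main} gives (T) in each of its directions. Suppose that $\drift\ne\vec0$ and $\vecu\cdot\drift\le0$. Every neighbourhood of $\vecu$ contains some $\vecu'$ with $\vecu'\cdot\drift<0$. For this vector $\sup_nX_n\cdot\vecu'<\infty$ a.s., so (T) fails in direction $\vecu$.

For $\vec w\perp\drift$ and $\eta>0$, the theorem applies to $\eta\drift\pm\vec w$. Hence $|X_n\cdot\vec w|\le\eta\,X_n\cdot\drift$ eventually, and $X_n\cdot\drift\to+\infty$. This gives the asymptotic direction.

In the nearest-neighbour case with $\drift=\vec0$, the processes $X$ and $-X$ have the same annealed law. The probability in the definition of (T), with $\beta=1$, is then at least $1/2$, so (T) and (T$'$) both fail.\qed

\section{Proof of Corollary~\ref{cor:speed}: Speed and fluctuations}

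Let $\vecu=\drift/\|\drift\|$, and complete it into an orthonormal basis $(\vecu,\vecu_2,\dots,\vecu_d)$. The polynomial condition $(P)_M$ of~\cite{BRS} asks that, for some $L$ above an explicit constant and some $\tilde L\le70L^3$, the walk leave the box
\[
\{x:\ |x\cdot\vecu|<L,\ |x\cdot\vecu_i|<\tilde L\text{ for }i\ge2\}
\]
at a point with $x\cdot\vecu<L$ with probability at most $L^{-M}$. Take $\tilde L=2L$. Such an exit point has scalar product at most $-L$ with one of the vectors $\vecu$, $\vecu\pm\vecu_i$. By Theorem~\ref{thm:main}, $(P)_M$ holds for every $M$.

Let $\tau_1<\tau_2<\cdots$ be the regeneration times in direction $\vecu$, defined as in~\cite{BRS}. For Dirichlet environments satisfying $(P)_M$ with $M\ge15d+5$, Theorems~1, 2 and~3 of~\cite{BRS} give the following.
\begin{itemize}
\item The time $\tau_1$ has finite moments of all orders $\beta<\kappa$.
\item If $\kappa>1$, then $X_n/n$ converges a.s.\ to a non-zero deterministic vector.
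\item If $\kappa>2$, the annealed invariance principle holds with non-degenerate covariance.
\end{itemize}
By~\cite[Theorem~1.1]{BSS}, condition (T) and a finite moment of $\tau_1$ of order larger than $2$ imply the quenched invariance principle. Together with Corollary~\ref{cor:T}, this proves (a) and (c).

Now assume $\kappa\le1$. The increments $\tau_{j+1}-\tau_j$ are i.i.d., with the law of $\tau_1$ conditioned on an event of positive probability. For $\beta<\kappa$, the Marcinkiewicz--Zygmund law of large numbers gives $\tau_j\le j^{1/\beta}$ eventually. Since $X_n\cdot\vecu\ge cj$ for $n\ge\tau_j$, we get $\liminf\log\|X_n\|/\log n\ge\kappa$.

For the upper bound we use the traps of~\cite{To09}. By symmetry we may assume $\drift\cdot\vec e_1>0$. Let $i$ attain the maximum in the definition of $\kappa$. Let $x$ be the first site visited at level $2j$, and let $Y_j$ be the time the walk then takes to leave $\{x,x+\vec e_i\}$. The environment at these two sites has not been used before, so the $Y_j$, $j\ge0$, are i.i.d.\ under $P_o$. The event that both $\omega_o(\vec e_i)$ and $\omega_{\vec e_i}(-\vec e_i)$ exceed $1-1/t$ has probability at least $ct^{-\kappa}$. Hence $P_o(Y_0>t)\ge ct^{-\kappa}$ for large $t$.

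Reaching level $2L$ takes time at least $Y_0+\dots+Y_{L-1}$. As $Y_0$ has infinite mean, $X_n\cdot\vec e_1/n\to0$. For $\beta>\kappa$, the probabilities
\[
P_o\Big(\max_{j<L}Y_j\le L^{1/\beta}\Big)\le\exp(-cL^{1-\kappa/\beta})
\]
are summable in $L$, so $X_n\cdot\vec e_1=O(n^\beta)$ a.s. By Corollary~\ref{cor:T}, $\|X_n\|=O(X_n\cdot\vec e_1)$, and (b) follows.\qed

\begin{thebibliography}{BoRaSa16}
\bibitem[Bo13]{Bo13} \textsc{Bouchet, \'E.} (2013) Sub-ballistic random walk in Dirichlet environment. \emph{Electron. J. Probab.} 18. arXiv:1205.5709.
\bibitem[BoRaSa16]{BRS} \textsc{Bouchet, \'E., Ram\'irez, A.\,F. and Sabot, C.} (2016) Sharp ellipticity conditions for ballistic behavior of random walks in random environment. \emph{Bernoulli} 22, no.~2, 969--994.
\bibitem[BoSaSa16]{BSS} \textsc{Bouchet, \'E., Sabot, C. and dos Santos, R.\,S.} (2016) A quenched functional central limit theorem for random walks in random environments under $(T)_\gamma$. \emph{Stochastic Process. Appl.} 126. arXiv:1409.5528.
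\bibitem[EnSa06]{ES06} \textsc{Enriquez, N. and Sabot, C.} (2006) Random walks in a Dirichlet environment. \emph{Electron. J. Probab.} 11, 802--817.
\bibitem[GuRa20]{GR} \textsc{Guerra, E. and Ram\'irez, A.\,F.} (2020) A proof of Sznitman's conjecture about ballistic RWRE. \emph{Comm. Pure Appl. Math.} 73.
\bibitem[Op26]{OAI} \textsc{OpenAI} (2026) Directional transience implies ballisticity. Preprint, \texttt{github.com/openai/math}.
\bibitem[Po19]{Po19} \textsc{Poudevigne, R.} (2019) Limit theorem for sub-ballistic random walks in Dirichlet environment in dimension $d\ge3$. arXiv:1909.03866.
\bibitem[Sa11]{Sa11} \textsc{Sabot, C.} (2011) Random walks in random Dirichlet environment are transient in dimension $d\ge3$. \emph{Probab. Theory Related Fields} 151, 297--317.
\bibitem[Sa13]{Sa13} \textsc{Sabot, C.} (2013) Random Dirichlet environment viewed from the particle in dimension $d\ge3$. \emph{Ann. Probab.} 41. arXiv:1007.2565.
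\bibitem[SaTo11]{ST11} \textsc{Sabot, C. and Tournier, L.} (2011) Reversed Dirichlet environment and directional transience of random walks in Dirichlet environment. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 47, 1--8.
\bibitem[Sl24]{Sl} \textsc{Slonim, D.\,J.} (2024) Directional transience of random walks in random environments with bounded jumps. \emph{ALEA Lat. Am. J. Probab. Math. Stat.}
\bibitem[Sz01]{Sz01} \textsc{Sznitman, A.-S.} (2001) On a class of transient random walks in random environment. \emph{Ann. Probab.} 29, 724--765.
\bibitem[Sz02]{Sz02} \textsc{Sznitman, A.-S.} (2002) An effective criterion for ballistic behavior of random walks in random environment. \emph{Probab. Theory Related Fields} 122, 509--544.
\bibitem[To09]{To09} \textsc{Tournier, L.} (2009) Integrability of exit times and ballisticity for random walks in Dirichlet environment. \emph{Electron. J. Probab.} 14, 431--451.
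\bibitem[To15]{To15} \textsc{Tournier, L.} (2015) Asymptotic direction of random walks in Dirichlet environment. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51. arXiv:1205.6199.
\end{thebibliography}

\end{document}
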